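\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\title[Subadditivity in positive characteristic]
{Subadditivity in positive characteristic for fibers of maximal Albanese dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\tw}{\widetilde w}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
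\newtheorem{say}[thm]{}
\newtheorem*{notation}{Notation}

\begin{document}

\begin{abstract}
We prove Iitaka's inequality, with Viehweg's refinement, for separable
fibrations in characteristic $p>0$ whose geometric generic fiber has maximal
Albanese dimension. There is no restriction on $p$, on the dimensions, on the
base, or on the singularities of the fiber.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

This paper is about Iitaka's inequality $C_{n,m}$ over an algebraically closed
field $k$ of characteristic $p>0$. Cascini, Ejiri, Koll\'ar and Zhang
\cite{CEKZ} showed that it can fail, even for separable fibrations in curves.
The geometric generic fibers of those fibrations are singular rational curves.
We show that singular fibers do no harm when they have maximal Albanese
dimension (see Definition \ref{mad}).

\begin{thm}\label{int1}
Let $f:X\to Y$ be a separable fibration between normal projective varieties
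over $k$. Assume that the geometric generic fiber has maximal Albanese
dimension. Then
$$
\kappa(X)\geq \kappa(Y)+\kappa(X_\eta).
$$
Moreover, if $\kappa(Y)\geq 0$, then every effective $\mathbb Q$-divisor
$\Delta$ on $X$ satisfies
$$
\kappa(X,K_X+\Delta)\geq
\kappa(X_\eta,K_{X_\eta}+\Delta|_{X_\eta})+\max\{\kappa(Y),\Var(f)\}.
$$
\end{thm}

Here $X_\eta$ is the generic fiber itself, so this is the strong form of the
problem in the sense of \cite{CEKZ}. The geometric generic fiber may be
non-normal, its Albanese map may be inseparable, and its Albanese variety need
not be ordinary. The coefficients of $\Delta$ are arbitrary. We use neither
resolution of singularities nor minimal models. There is also a relative
statement, with no assumption on $\kappa(Y)$.

\begin{thm}\label{int2}
Let $f$ and $\Delta$ be as in Theorem \ref{int1}, and let $Y$ be smooth. Then
$$
\kappa(X,K_{X/Y}+\Delta)\geq
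\kappa(X_\eta,K_{X_\eta}+\Delta|_{X_\eta})+\Var(f).
$$
In particular, $K_{X/Y}$ is $\mathbb Q$-linearly equivalent to an effective
divisor.
\end{thm}

Over $\mathbb C$, the inequality for fibers of maximal Albanese dimension is
due to Fujino \cite{Fu}. His proof uses Koll\'ar's theorem for fibers of
general type \cite{Ko1} and a canonical bundle formula. Proofs of the whole
conjecture in characteristic zero have recently been announced \cite{Op,FX}.
All these arguments use Hodge theory. In characteristic $p$, the Hodge bundle
of a family of abelian varieties need not even be nef \cite{MB}.

Earlier results in characteristic $p$ restrict the dimension or the base. Chen
and Zhang \cite{CZ} treated relative dimension one, with $X_\eta$ replaced by
the normalization of the geometric generic fiber. Threefolds with $p>5$ are
studied in \cite{EZ,Zh}. Bases of general type, elliptic curves and abelian
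varieties are treated in \cite{Pa2,Ej,Ba}, under conditions on the Frobenius
of the fiber. The result closest to ours is Patakfalvi's \cite{Pa3}. For smooth
$X$ and $Y$ and an integral non-uniruled geometric generic fiber, he proved
that $K_{X/Y}$ is pseudo-effective. He deduced Iitaka's inequality when $Y$ is
of general type and $K_{X_\eta}$ is big. For fibers of maximal Albanese
dimension, our theorems give effectivity and remove both of these hypotheses.
We say nothing about other non-uniruled fibers, or about inseparable
fibrations.

The proof regards the generic point of $X$ as a marked point of the fiber, and
works over a smallest field of definition $K_1$ of the pointed fiber. Each
prime divisor of $X$ gives a smooth local model of the fiber around the marked
point. On these models we estimate the poles of twisted differential forms.
The theorem of the cube and the Frobenius trace make the poles arbitrarily
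small. Determinants of such forms detect all of $K_1$, and a second use of the
trace turns the determinants into pluricanonical forms on $X$.

Several ingredients adapt known ideas. The passage to powers of the fiber is
Viehweg's fiber product trick \cite{Vi}. The use of determinants to detect
moduli is modeled on Koll\'ar's ampleness lemma \cite{Ko2}. The Frobenius trace
was used to prove semipositivity in \cite{Pa1}, and to study irregular
varieties in \cite{HP}. The estimate on abelian varieties is Tate's limit
argument for canonical heights.

The paper is arranged as follows. Section \ref{s1} states the problem and the
tools that we quote. Section \ref{s2} attaches a projective model and two
sheaves of forms to a variety of maximal Albanese dimension. Section \ref{s3}
constructs the local models and proves the estimates. The theorems are proved
in Section \ref{s4}. Section \ref{s5} contains the estimate on abelian
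varieties, which is used in Section \ref{s3}.

\begin{notation}
The field $k$ is algebraically closed of characteristic $p>0$, and all other
fields contain $k$.
\begin{itemize}
\item[(i)] Varieties are integral. A \emph{fibration} is a morphism
$f:X\to Y$ of normal projective varieties over $k$ with $f_*\cO_X=\cO_Y$ and
$n=\dim X-\dim Y>0$. We put $K=k(Y)$. The generic fiber is $X_\eta$ and the
geometric generic fiber is $X_{\overline\eta}$. We call $f$ \emph{separable}
if $X_{\overline\eta}$ is integral. A prime divisor on $X$ is
\emph{horizontal} if it dominates $Y$, and \emph{vertical} otherwise.

\item[(ii)] Let $D$ be a Weil $\mathbb Q$-divisor on a normal projective
variety $Z$. If no positive multiple of $D$ has a non-zero section, then
$\kappa(Z,D)=-\infty$. Otherwise $\cN(D)$ denotes the field generated by the
ratios of two sections of the same multiple of $D$, and $\kappa(Z,D)$ is its
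transcendence degree over the ground field.

\item[(iii)] As in \cite{CEKZ}, $\kappa(Z)$ is the minimum of
$\kappa(Z',K_{Z'})$ over all normal projective birational models $Z'$ of $Z$.
It equals $\kappa(Z,K_Z)$ if $Z$ is smooth.

\item[(iv)] We write $\trdeg$ for the transcendence degree over $k$, unless
another field is indicated. A \emph{field of definition} is always
algebraically closed, with finite transcendence degree.
\end{itemize}
\end{notation}

\section{Preliminaries}\label{s1}

The following form of Iitaka's problem is taken from
\cite[Question 1.2]{CEKZ}.

\begin{ques}\label{ques}
For which fibrations $f:X\to Y$ does
$\kappa(X)\geq\kappa(Y)+\kappa(X_\eta)$ hold?
\end{ques}

\begin{defn}[cf.~\cite{Vi}]\label{var}
Let $f$ be a separable fibration. Its \emph{variation} $\Var(f)$ is the least
transcendence degree of an algebraically closed subfield
$K_0\subset\overline K$ such that $X_{\overline\eta}$ is birational to the
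base change of a variety over $K_0$.
\end{defn}

In place of semistable reduction we use the reduced fiber theorem. See
\cite{BLR2}, and \cite[Tag 09IL]{St} for this formulation.

\begin{thm}\label{rft}
Let $V$ be an excellent discrete valuation ring, and let $Z$ be a flat
$V$-scheme of finite type. There is a finite extension of the fraction field of
$V$ with the following property. If $\widetilde V$ is the integral closure of
$V$ in this extension, then the normalization of $Z\otimes_V\widetilde V$ is
smooth over $\widetilde V$ at the generic points of all its fibers.
\end{thm}

\begin{say}[The trace]\label{trace}
Let $Z$ be a normal variety of dimension $n$ over an algebraically closed
field. Let $t_1,\dots,t_n$ be a separating transcendence basis of its function
field, and put $dt=dt_1\wedge\dots\wedge dt_n$. The trace of a rational
$n$-form is defined by
$$
\Tr\Bigl(\sum_{0\leq\alpha_i<p}g_\alpha^p\,t^\alpha\,dt\Bigr)
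=g_{(p-1,\dots,p-1)}\,dt .
$$
It does not depend on $t$; see \cite[Section 1.3]{BK}. It is additive,
commutes with extension of the ground field, and satisfies
$\Tr(g^p\sigma)=g\Tr(\sigma)$. So for a line bundle $M$ and $q=p^e$, the
iterate $\Tr^e$ takes rational sections of $\omega_Z\otimes M^{q}$ to rational
sections of $\omega_Z\otimes M$. The formula gives the following facts.
\begin{itemize}
\item[(a)] $\Tr(\omega_Z(D))\subset\omega_Z(D)$ for every effective divisor
$D$. Equality holds for $D=0$ on the smooth locus, and for a prime divisor $D$
at its generic point.
\item[(b)] Let $y_1,\dots,y_n$ be local coordinates centered at a smooth point
$x$, and let $g$ be regular at $x$. Then $\Tr^e(g\,dy)(x)=c^{1/q}dy$, where $c$
is the coefficient of $(y_1\cdots y_n)^{q-1}$ in $g$.
\end{itemize}
\end{say}

The next result is a special case of \cite[Lemma 13.1]{Ga}. A detailed proof is
in \cite[Section 2]{BB}.

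\begin{thm}\label{gabber}
Let $\cG$ be a coherent sheaf of rational $n$-forms on $Z$ with
$\Tr(\cG)\subset\cG$. Then the decreasing sequence of sheaves $\Tr^e(\cG)$ is
eventually constant.
\end{thm}

By a \emph{triple} we mean $(F,x,\cF)$, where $F$ is a normal projective
variety, $x$ is a smooth rational point, and $\cF$ is a coherent sheaf of
rational top forms which equals $\omega_F$ near $x$.

\begin{lem}\label{descent}
Let $k_1$ and $k_2$ be algebraically closed subfields, of finite transcendence
degree, of an algebraically closed field $k'$. Let $T$ be a projective variety
or a triple over $k_1$. If $T\otimes k'$ is defined over $k_2$, then $T$ is
defined over a subfield of $k_1$ of transcendence degree at most
$$
\trdeg k_2-\trdeg_{k_1}(k_1k_2).
$$
\end{lem}

\begin{proof}
Put $s=\trdeg_{k_1}(k_1k_2)$. Spread out the object over $k_2$ to a family over
an affine $k$-variety $S$, where $k_2$ is an algebraic closure of $k(S)$.
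Choose $s$ regular functions on $S$ which are algebraically independent over
$k_1$ in $k'$. They define a dominant morphism $y:S\to\mathbb A^s_k$. After
shrinking $S$, all fibers of $y$ have dimension at most $\dim S-s$.

Spread out the isomorphism over $k'$. We get a $k_1$-variety $S'$ and a
$k$-morphism $S'\to S$ such that the pull-back of the family is isomorphic to
$T\times S'$. The induced morphism $S'\to\mathbb A^s_{k_1}$ is dominant. Its
image therefore contains a point $c$ with coordinates in $k$. Take a
$k_1$-point of $S'$ over $c$. Its image in $S$ lies in $y^{-1}(c)$, so its
residue field has transcendence degree at most $\dim S-s$. The algebraic
closure of this residue field in $k_1$ is a field of definition of $T$.
\end{proof}

\section{Albanese models and sheaves of forms}\label{s2}

In this section the ground field is algebraically closed.

\begin{defn}\label{mad}
A variety has \emph{maximal Albanese dimension} if it has a rational map to an
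abelian variety which is generically finite onto its image. The map is allowed
to be inseparable.
\end{defn}

\begin{say}[The Albanese model]\label{model}
Let $Z$ be such a variety. A rational map from a smooth variety to an abelian
variety is a morphism \cite[4.4, Theorem 1]{BLR1}. Hence the Albanese map of
the smooth locus of $Z$ is universal among rational maps from $Z$ to abelian
varieties. Let $A$ be its target, and let $F$ be the normalization of the
closure of its image in the function field of $Z$. We obtain a finite morphism
$$
a:F\to A .
$$
We call $F$ the \emph{Albanese model} of $Z$. It depends functorially on the
function field. Its formation commutes with extensions of algebraically closed
fields, because that of the Albanese variety does \cite{ACV}.
\end{say}

\begin{prop}\label{basic}
Let $F$ be an Albanese model.
\begin{itemize}
\item[(1)] Every rational map from a smooth variety to $F$ is a morphism.
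\item[(2)] The group $\Aut(F)_{\mathrm{red}}$ has countably many components,
and its identity component is an abelian variety.
\end{itemize}
\end{prop}

\begin{proof}
In (1), the composite with $a$ is a morphism. It lifts to $F$ because $a$ is
finite and the source is normal. In (2), countability holds for every
projective variety. The identity component acts on $A$ by translations. The
resulting homomorphism to $A$ has finite kernel, since $a$ is finite. So the
identity component is proper.
\end{proof}

\begin{say}\label{sheaf}
Let $h$ be a rational function on $F$, and let $n=\dim F$. Let $\cG_0$ be the
image of $\Omega^n_F$ in the sheaf of rational $n$-forms, and put
$$
\cG_h=\sum_{e\geq0}\Tr^e(\cG_0+h\,\cG_0).
$$
By \ref{trace}(a), this sheaf lies in $\omega_F(D)$, where $D$ is the polar
divisor of $h$. So it is coherent. It is stable under $\Tr$. Using Theorem
\ref{gabber}, we define
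$$
\cF_h=\Tr^e(\cG_h)\qquad(e\gg0).
$$
The sheaf $\cF_0$, obtained for $h=0$, depends only on $F$. The construction
commutes with extension of the ground field.
\end{say}

\begin{prop}\label{forms}
These sheaves have the following properties.
\begin{itemize}
\item[(1)] $\cF_0\subset\cF_h$ and $\Tr(\cF_h)=\cF_h$.
\item[(2)] $\cF_0=\cF_h=\omega_F$ at every smooth point where $h$ is regular.
\item[(3)] The function $h$ has a pole along a prime divisor if and only if
$\cF_h\neq\cF_0$ at its generic point.
\item[(4)] Let $\rho:U\to F$ be a birational morphism from a smooth variety
such that $h\circ\rho$ is regular. Then sections of $\cF_h$ pull back to
regular forms on $U$.
\end{itemize}
\end{prop}

\begin{proof}
(1) holds by construction, and (2) follows from \ref{trace}(a). Suppose that
$h$ has a pole along $D$. At the generic point of $D$, the sheaf $\cG_h$
contains $\omega_F(D)$, and so does $\cF_h$ by \ref{trace}(a). With (2), this
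proves (3). In (4), the sheaf $\rho_*\omega_U$ contains $\cG_0+h\,\cG_0$ and is
stable under $\Tr$. Hence it contains $\cF_h$.
\end{proof}

The next example shows that $\kappa(X_\eta)$ can exceed the Kodaira dimension
of the geometric generic fiber in our setting.

\begin{ex}\label{example}
Let $p$ be odd. Take an elliptic curve $C$ over $k$, a function $g\in k(C)$
with a simple zero, and an element $t\in K\setminus K^p$. Let $X_\eta$ be the
regular projective curve over $K$ with function field
$$
K(C)(z),\qquad z^p=g^2+t .
$$
Over $\overline K$ this field becomes $\overline K(C)(g^{1/p})$. So
$X_{\overline\eta}$ is integral, and its normalization is an elliptic curve.
Above a simple zero of $g$, the displayed equation defines a regular point over
$K$. Over $\overline K$ it defines the cusp $(z-t^{1/p})^p=g^2$. Thus $X_\eta$
has arithmetic genus at least two, and $\kappa(X_\eta)=1$.
\end{ex}

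\section{Fields of definition and local estimates}\label{s3}

From now on, $f:X\to Y$ is a separable fibration such that $X_{\overline\eta}$
has maximal Albanese dimension.

\begin{say}[The divisor $K_f$]\label{Kf}
Let $E$ be a prime divisor on $X$, and put $V_E=\cO_{X,E}\cap K$. If $E$ is
horizontal, then $V_E=K$. If $E$ is vertical, then $V_E$ is a discrete
valuation ring whose residue field has transcendence degree $\dim Y-1$. It is
then the local ring of a prime divisor on a normal projective model of $Y$
(Zariski's lemma, cf.~\cite[Lemma 2.45]{KM}).

In both cases $\cO_{X,E}$ is a flat local complete intersection over $V_E$. Its
relative dualizing module
$$
\omega_E=\omega_{\cO_{X,E}/k}\otimes\omega_{V_E/k}^{-1}
\subset\Omega^n_{k(X)/K}
$$
defines an order $\ord_E\sigma$ for $\sigma\in\Omega^n_{k(X)/K}$. For
$\sigma\ne0$ we put $K_f=\sum_E(\ord_E\sigma)E$. This divisor restricts to
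$K_{X_\eta}$. If $Y$ is smooth, then regular top forms on $Y$ near $f(E)$ lie
in $\omega_{V_E/k}$, and so $K_{X/Y}\geq K_f$.
\end{say}

\begin{say}[Places]
Fix an algebraic closure $\LL$ of $k(X)$, and take $\overline K\subset\LL$. A
\emph{place} is a valuation $w:\LL^\times\to\mathbb Q$ which extends $\ord_E$
for some prime divisor $E$ on $X$. Its valuation ring is $\cO_w$. For a
$\mathbb Q$-divisor $D$, we write $D(w)$ for the coefficient of $E$ in $D$. We
put
$$
\ell=\Omega^n_{k(X)/K}\otimes_{k(X)}\LL,\qquad
w(\sigma\otimes c)=\ord_E\sigma+w(c),
$$
and we extend $w$ to the tensor powers of $\ell$.
\end{say}

\begin{lem}\label{norm}
Let $D$ be a $\mathbb Q$-divisor on $X$, and let $m\geq1$. Suppose that
$0\neq\tau\in\ell^{\otimes m}$ satisfies $w(\tau)+mD(w)\geq0$ for all places.
Then $\kappa(X,K_f+D)\geq0$. If $z\in\LL$ and $z\tau$ satisfies the same
inequalities, then $z$ is algebraic over $\cN(K_f+D)$.
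\end{lem}

\begin{proof}
Both $\tau$ and $z$ are defined over an extension of $k(X)$ of some finite
degree $d$. Consider the norm of $\tau T-z\tau$, where $T$ is a variable. Each
coefficient is a sum of products of $d$ conjugates of $\tau$ or $-z\tau$. The
set of places is stable under conjugation. Hence each coefficient is a section
of $md(K_f+D)$. The leading coefficient is not zero, and $z$ is a root.
\end{proof}

\begin{say}[The field $K_1$]\label{setup}
Fix $h\in k(X)$. Let $P$ be the horizontal part of its polar divisor on $X$,
with $P=0$ if $h=0$. Let $F$ be the Albanese model of $X_{\overline\eta}$, and
put $\cF=\cF_h$.

The inclusion $\overline K(F)=\overline K\,k(X)\subset\LL$ is a point
$x_0\in F(\LL)$, which lies over the generic point of $F$. The fiber of
$\omega_{F_\LL}$ at $x_0$ is $\ell$. An element of $k(X)$ is a function on $F$,
and its value at $x_0$ is the same element, viewed in $\LL$.

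Among the fields of definition in $\LL$ of the triple $(F_\LL,x_0,\cF_\LL)$,
choose one of least transcendence degree. Call it $K_1$, and let
$(F_1,x_1,\cF)$ be the triple over $K_1$. Then $F_1$ is an Albanese model. It
carries sheaves $\cF_0\subset\cF$, each of which is mapped onto itself by
$\Tr$.

Let $b:F_1\to A_1$ be the Albanese map with $b(x_1)=0$. Choose a symmetric very
ample line bundle $\Theta$ on $A_1$, trivialized at $0$. Choose a basis
$\theta_0,\dots,\theta_r$ of $H^0(A_1,\Theta)$ with $\theta_0(0)\ne0$. The
bundle $L=b^*\Theta$ is ample and is trivialized at $x_1$. For every $l\geq1$,
the sections
$$
\theta_{i,l}=b^*[l]^*\theta_i\in H^0(F_1,L^{l^2})
$$
have no common zero. Here we use the isomorphism
$[l]^*\Theta\simeq\Theta^{l^2}$ which respects the trivializations. Finally, we
choose a finitely generated $k$-algebra $\Lambda\subset K_1$ over which $A_1$
extends to an abelian scheme, together with $\Theta$, its trivialization and
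the $\theta_i$.
\end{say}

\begin{lem}\label{halg}
The element $h$ is algebraic over $\overline KK_1$.
\end{lem}

\begin{proof}
Let $D\subset F$ be the polar set of $h$, and let $G$ be its reduced stabilizer
in $\Aut(F)$. By Proposition \ref{basic}(2), $G$ has countably many components,
and $G^0$ is an abelian variety. The orbits of $G^0$ in $F\setminus D$ are
complete, so $h$ is invariant under $G^0$.

Let $\LL'\supset\LL$ be an uncountable algebraically closed field. By the above,
$h(gx_0)$ takes only countably many values as $g$ runs through $G(\LL')$. Let
$\varphi:F_1\otimes\LL'\to F\otimes\LL'$ be the given isomorphism of triples,
and let $\gamma\in\Aut(\LL'/\overline KK_1)$. The automorphism
$g=\varphi^\gamma\circ\varphi^{-1}$ preserves $\cF$ and $\cF_0$, and sends
$x_0$ to $\gamma(x_0)$. By Proposition \ref{forms}(3), it lies in $G(\LL')$.
Since $\gamma(h)=h(gx_0)$, the element $h$ has only countably many conjugates
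over $\overline KK_1$. A transcendental element would have uncountably many.
\end{proof}

We now construct the local models.

\begin{lem}\label{smooth}
For every prime divisor $E$ on $X$, there is a finite extension
$K'\subset\overline K$ of $K$ with the following property. For each place $w$
above $E$, the ring $R'=\cO_w\cap K'k(X)$ is essentially smooth over
$V'=\cO_w\cap K'$, and $w(\sigma)\geq0$ for all $\sigma\in\Omega^n_{R'/V'}$.
\end{lem}

\begin{proof}
Put $R=\cO_{X,E}$ and $V=V_E$. Given $K'$, let $\widetilde V$ be the integral
closure of $V$ in $K'$. The ring $R\otimes_V\widetilde V$ is a domain, since
$f$ is separable. Let $\widetilde R$ be its normalization. Then $R'$ is the
localization of $\widetilde R$ at a maximal ideal.

If $E$ is vertical, then $R$ is the local ring of a flat $V$-scheme of finite
type at a generic point of its special fiber. We choose $K'$ by Theorem
\ref{rft}. If $E$ is horizontal, we choose $K'$ so that the normalization of
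$X_\eta\otimes K'$ is geometrically normal, and hence smooth in codimension
one. In both cases $R'$ is essentially smooth over $V'$.

The relative dualizing module of $R\otimes_V\widetilde V$ over $\widetilde V$
is $\omega_E\otimes_V\widetilde V$, by flat base change. Duality for the finite
birational extension $R\otimes_V\widetilde V\subset\widetilde R$ gives
$$
\omega_{\widetilde R/\widetilde V}
=\operatorname{Hom}_{R\otimes\widetilde V}
(\widetilde R,\omega_E\otimes_V\widetilde V)
\subset\omega_E\otimes_V\widetilde V
$$
inside $\Omega^n_{K'k(X)/K'}$. Localizing, we get
$\Omega^n_{R'/V'}\subset R'\omega_E$.
\end{proof}

\begin{say}[Local models]\label{chart}
For each $E$, take $K'$ as in Lemma \ref{smooth}. Choose a finite extension
$\LL_E\subset\LL$ of $K'k(X)$ which contains $\Lambda$ and over which the
rational map $X_\eta\otimes_K\LL\dashrightarrow A_1\otimes\LL$ given by $b$ is
defined. Let $w$ be a place above $E$, and put $O=\cO_w\cap\LL_E$. This is a
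discrete valuation ring. We construct a smooth $O$-scheme $U$ with integral
special fiber, and a section $u$, with the following properties.
\begin{itemize}
\item[(U1)] There is a birational morphism $\rho:U_\LL\to F_\LL$ which sends
$u$ to $x_0$ and is an isomorphism near this point.
\item[(U2)] The function $h\circ\rho$ is regular on $U_\LL$.
\item[(U3)] There is an \'etale morphism $t=(t_1,\dots,t_n):U\to\mathbb A^n_O$
such that $w(dt(x_0))\geq-nP(w)$.
\item[(U4)] Every element of $\cO_{X,E}$, viewed as a function on $F$, is
regular on $U$ at the closed point of $u$.
\end{itemize}

Write $R'$ as the local ring of a smooth integral $V'$-scheme $U_0$ at a point
$\xi$. Shrink $U_0$ around $\xi$ so that it has \'etale coordinates
$t_1,\dots,t_n$. If $P(w)=0$, we can also make $h$ regular on $U_0\otimes K'$.
Indeed, either $h\in R'$, or $\xi$ is a generic point of the special fiber and
we remove the closure of the polar divisor in the generic fiber. If $P(w)>0$,
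we make $1/h$ regular on $U_0$.

Put $U=U_0\otimes_{V'}O$, and let $u$ be the section given by $R'\subset O$.
Then (U1) follows from Proposition \ref{basic}(1), and (U4) is clear. Lemma
\ref{smooth} gives $w(dt(x_0))\geq0$. So (U2) and (U3) hold when $P(w)=0$.

Suppose that $P(w)>0$. Let $c\in O$ be the value of $1/h$ on $u$, so that
$w(c)=P(w)$. Shrink $U$ so that the functions $t_i-t_i(u)$ generate the ideal
of $u$. Replace $U$ by its base change along
$$
\mathbb A^n_O\to\mathbb A^n_O,\qquad t'\mapsto t(u)+ct',
$$
and take $t'$ as the new coordinates. The generic fiber is unchanged, $u$
lifts, and (U3) holds. The function $1/(ch)$ is now regular, and it equals $1$
on $u$. Removing its zeros gives (U2).

In both cases, we finally remove the components of the special fiber which do
not meet $u$. We make these choices once for each of the finitely many
valuations of $\LL_E$ above $E$.
\end{say}

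\begin{say}[The orders $\tw$]
The special fiber of $U$ is smooth and connected, and has a rational point. So
it is geometrically integral. The order along the special fiber of
$U_w=U\otimes_O\cO_w$ is then a valuation $\tw$ of $\LL(F)$ which extends $w$.

Extend $\rho^*L$ to a line bundle $L_U$ on $U$ in such a way that the
trivialization at $x_0$ generates $u^*L_U$. This determines $L_U$, because the
special fiber is an irreducible principal divisor. For integers $i,j\geq0$, the
bundle $\omega_{U/O}^i\otimes L_U^j$ defines an order $\tw(\sigma)$ for
rational sections $\sigma$ of $\omega^i\otimes L^j$ on $F_\LL$. This order is
additive on products.
\end{say}

\begin{lem}\label{two}
Let $M=\omega^i\otimes L^j$.
\begin{itemize}
\item[(1)] If $\sigma$ is a rational section of $\omega\otimes M^p$, then
$\tw(\Tr\sigma)\geq\tw(\sigma)/p$.
\item[(2)] If $\sigma$ is a section of $M$ which is regular on $U_\LL$, then
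its value $\sigma(x_0)\in\ell^{\otimes i}$ satisfies
$w(\sigma(x_0))\geq\tw(\sigma)-inP(w)$.
\end{itemize}
\end{lem}

\begin{proof}
After multiplying $\sigma$ by a constant in $\LL$, we may assume
$\tw(\sigma)=0$. The ring $\cO_w$ is perfect, and $U_w$ is \'etale over
$\mathbb A^n_{\cO_w}$. Hence the monomials $t^\alpha$ with $0\leq\alpha_i<p$
form a basis of the valuation ring of $\tw$ over its subring of $p$-th powers.
Now (1) follows from the formula in \ref{trace}. In (2), the section $\sigma$
is regular on $U_w$, as one sees by normality over a finite extension of $O$.
Restrict it to $u$ and apply (U3).
\end{proof}

\begin{defn}\label{height}
For $z\in K_1$, put $z^-(w)=\max\{0,-w(z)\}$. A \emph{height} is a function on
the set of places of the form $H=z_1^-+\dots+z_s^-$, with
$z_1,\dots,z_s\in K_1$.
\end{defn}

\begin{lem}\label{bound}
Heights give the following bounds, valid at all places.
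\begin{itemize}
\item[(1)] There is a height $H$ such that $\tw(\theta_{i,l})\geq-H(w)$ for all
$i$ and $l$.
\item[(2)] Let $\sigma$ be a rational section of $\omega^i\otimes L^j$ on $F_1$
which is regular at $x_1$. Then there is a height $H$ such that
$\tw(\sigma)\geq-H(w)$.
\end{itemize}
\end{lem}

\begin{proof}
We first note that a real function $e$ on the set of places is bounded above by
a height if it has the following three properties.
\begin{itemize}
\item[(a)] For each $E$, it is bounded above on the places above $E$.
\item[(b)] For all but finitely many $E$, we have $e\leq0$ at the places above
$E$.
\item[(c)] If $w$ is trivial on $K_1$, then $e(w)\leq0$.
\end{itemize}
Indeed, let $y$ be a transcendence basis of $K_1$ over $k$. The places above
the exceptional divisors in (b) have only finitely many restrictions to $k(y)$.
A place is trivial on $K_1$ exactly when it is trivial on $k(y)$. For each
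non-trivial restriction, choose an element of $k(y)$ with sufficiently negative
value. These elements define the required height.

We prove (1). Proposition \ref{neron} below gives
$\tw(\theta_{i,l})\geq-e(w)$ for all $i$ and $l$. Here $e(w)$ depends only on
the restriction of $w$ to $\LL_E$, and $e(w)=0$ if $\Lambda\subset\cO_w$. So
$e$ satisfies (a), (b) and (c).

We prove (2), with $e(w)=-\tw(\sigma)$. The section $\sigma$ is defined over a
finite extension of $\LL_E$. Hence $e$ takes finitely many values above $E$,
which gives (a).

For (b), choose a separating transcendence basis $y_1,\dots,y_n$ of $k(X)$ over
$K$. The local ring of $F_\LL$ at $x_0$ is a localization of
$k(X)\otimes_K\LL$. So we can write
$$
\sigma=\frac{g_1}{g_2}\,(dy)^i\,\theta_{0,1}^{\,j},\qquad
g_1,g_2\in k(X)\otimes_K\LL,\quad g_2(x_0)\ne0 .
$$
Write $g_1$ and $g_2$ as finite sums of pure tensors. Outside finitely many $E$,
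all their factors and all the $y_\alpha$ are integral at $w$, the value
$g_2(x_0)$ is a unit at $w$, and $\tw(\theta_{0,1})\geq0$. By (U4), the form
$dy$ and the function $g_1/g_2$ are then regular on $U_w$ at the closed point
of $u$. Thus $\tw(\sigma)\geq0$.

For (c), suppose that $K_1\subset\cO_w$. Then $A_1$ has constant reduction at
$w$, and the N\'eron mapping property extends $b\circ\rho$ to a $K_1$-morphism
$U_w\to A_1$. As $U_w$ is normal and $b$ is finite, this lifts to a
$K_1$-morphism $U_w\to F_1$. The lift sends the whole section $u$ to $x_1$, and
it pulls $L$ back to $L_U$. Hence $\sigma$ is regular at the closed point of
$u$, and $\tw(\sigma)\geq0$.
\end{proof}

\begin{say}\label{choice}
Choose $j_0,j_1\geq1$ such that $\cF_0\otimes L^{j_0}$ is globally generated
and $L^{j_1}$ is very ample. Then choose $j\geq j_0+nj_1$ so large that, for
$\cG=\cF$ and for $\cG=\cF_0$, the sheaf $\cG\otimes L^j$ is globally generated
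and
$$
\Tr:H^0(F_1,\cG\otimes L^{pd})\to H^0(F_1,\cG\otimes L^{d})
$$
is surjective for all $d\geq j$. The last condition holds for large $j$ by
Serre vanishing, applied to the kernel of the surjection
$\Tr:\mathrm{Frob}_*\cG\to\cG$. We put
$$
W_0=H^0(F_1,\cF_0\otimes L^j)\subset W=H^0(F_1,\cF\otimes L^j).
$$
\end{say}

\begin{prop}\label{small}
There is a height $H$ with the following properties for every $\varepsilon>0$.
\begin{itemize}
\item[(1)] For all large $q=p^e$, the space $H^0(F_1,\cF\otimes L^{qj})$ is
spanned by sections $v$ with $\tw(v)\geq-\varepsilon qH(w)$ for all $w$.
\item[(2)] Each of $W$ and $W_0$ has a basis consisting of sections $s$ with
$\tw(s)\geq-\varepsilon H(w)$ for all $w$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\cG$ be $\cF$ or $\cF_0$. The graded module
$\bigoplus_{d\geq0}H^0(\cG\otimes L^d)$ is finitely generated over the algebra
generated by the $\theta_{i,1}$. Fix finite sets of homogeneous generators. By
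Lemma \ref{bound}, there is one height $H$ such that $\tw\geq-H$ on these
generators and on all the $\theta_{i,l}$. Then $H^0(\cG\otimes L^d)$ is spanned
by sections with $\tw\geq-(d+1)H$.

Fix $l$. The sections $\theta_{i,l}$ define a finite morphism to projective
space. So the module is also finitely generated over the algebra which they
generate, say in degrees at most $d_l$. It follows that $H^0(\cG\otimes L^d)$
is spanned by sections with
$$
\tw\geq-\Bigl(\frac d{l^2}+d_l+1\Bigr)H .
$$
Take $l$ with $j/l^2\leq\varepsilon/2$, and put $d=qj$ with $q$ large. This
proves (1), and also its analogue for $\cF_0$. The map $\Tr^e$ is semilinear
and surjective, so it takes these spanning sets to spanning sets of $W$ and
$W_0$. Lemma \ref{two}(1) now gives (2).
\end{proof}

The same height $H$ serves for all $\varepsilon$. This is essential in the next
section.

\section{Main Theorem}\label{s4}

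The following statement contains both theorems of the introduction.

\begin{thm}\label{main}
Let $f:X\to Y$ be a separable fibration whose geometric generic fiber has
maximal Albanese dimension. Let $\Delta$ be an effective $\mathbb Q$-divisor on
$X$, and put $\kappa_\eta=\kappa(X_\eta,K_{X_\eta}+\Delta|_{X_\eta})$. Then
$\kappa_\eta\geq0$ and
$$
\kappa(X,K_f+\Delta)\geq\kappa_\eta+\Var(f).
$$
If $\kappa(Y)\geq0$, then
$$
\kappa(X,K_X+\Delta)\geq\kappa_\eta+\max\{\kappa(Y),\Var(f)\}.
$$
\end{thm}

We first reduce the theorem to a statement about the field $K_1$.

\begin{lem}[Reduction Lemma]\label{reduction}
Theorem \ref{main} follows if, for every $h\in k(X)$ and in the notation of
\ref{setup}, the following holds:
\begin{equation}\label{key}
\kappa(X,K_f+nP)\geq0,\ \text{and $K_1$ is algebraic over }\cN(K_f+nP).
\end{equation}
\end{lem}

\begin{proof}
The case $h=0$ gives $\kappa(X,K_f)\geq0$. So there is an effective divisor
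$D\sim_{\mathbb Q}K_f+\Delta$, and $\kappa_\eta\geq0$. Put
$\cN=\cN(K_f+\Delta)$.

There are $\kappa_\eta$ functions in $k(X)$, algebraically independent over
$K$, whose poles on $X_\eta$ lie in $\Supp D$. Let $h$ be one of them. Then
$nP\leq cD$ for some integer $c>0$, and
$$
K_f+nP\leq K_f+\Delta+cD\sim_{\mathbb Q}(1+c)(K_f+\Delta).
$$
Hence $\cN(K_f+nP)\subset\cN$. By \eqref{key} and Lemma \ref{halg}, the element
$h$ is algebraic over $K\cN$. Therefore
\begin{equation}\label{rel}
\trdeg_K(K\cN)\geq\kappa_\eta .
\end{equation}
By \eqref{key} for $h=0$, the variety $F_\LL$ is defined over the algebraic
closure of $\cN$ in $\LL$. Lemma \ref{descent} gives
$$
\Var(f)\leq\trdeg\cN-\trdeg_K(K\cN).
$$
Together with \eqref{rel}, this proves the first inequality.

Now let $\kappa(Y)\geq0$. Only finitely many prime divisors of $X$ have images
of codimension at least two in $Y$. So there is a normal projective model
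$Y'\to Y$ on which $V_E$ is the local ring of a prime divisor for every
vertical $E$. We have $\kappa(Y',K_{Y'})\geq\kappa(Y)$. By the definition of
$K_f$, the product of a section of $m(K_f+\Delta)$ and a section of $mK_{Y'}$
is a section of $m(K_X+\Delta)$. Hence $\cN(K_X+\Delta)$ contains both $\cN$
and the subfield $\cN(K_{Y'})$ of $K$. Its transcendence degree is at least
$\trdeg\cN$, and also at least $\kappa(Y',K_{Y'})+\trdeg_K(K\cN)$. The second
inequality follows.
\end{proof}

\begin{proof}[Proof of the theorem]
Fix $h$. We must prove \eqref{key}. We use the notation of \ref{setup} and
\ref{choice}, and we put $M=\omega\otimes L^j$ on the smooth locus of $F_1$.

Let $\phi$ be the rational map from $F_1$ to projective space defined by $W$.
By the choice of $j$, the space $W$ contains $\sigma\cdot H^0(L^{j_1})$ for some
$\sigma$ with $\sigma(x_1)\neq0$. Hence $\phi$ is birational onto its image,
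and is an immersion near $x_1$. Let $F'$ be the closure of the image. Choose
$d_0\geq1$ such that $F'$ is cut out by forms of degree $d_0$, and fix an
integer $\nu\geq\dim\operatorname{Sym}^{d_0}W$.

Let $K_2$ be an algebraic closure of $K_1(F_1^\nu)$. Let
$x^{(1)},\dots,x^{(\nu)}\in F_1(K_2)$ be the points given by the projections,
and put $x^{(0)}=x_1$. Evaluation gives an injection
\begin{equation}\label{ev}
W\otimes K_2\hookrightarrow\bigoplus_{i=0}^{\nu}M|_{x^{(i)}} .
\end{equation}
Choose bases of $W$ and of $W_0$. For $I\subset\{0,\dots,\nu\}$ with
$|I|=\dim W$, let
$$
[I]\in\bigotimes_{i\in I}M|_{x^{(i)}}
$$
be the corresponding minor of \eqref{ev}. In the same way we define minors
$[J]_0$ for $W_0$, where $|J|=\dim W_0$. We give $[I]$ the multidegree
$(\mathbf 1_I;1,0)$ and $[J]_0$ the multidegree $(\mathbf 1_J;0,1)$ in
$\mathbb Z^{\nu+1}\times\mathbb Z^2$.

Consider two monomials in the non-zero minors which have the same multidegree.
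Their ratio is an element of $K_2$ which does not depend on the bases. Let $Q$
be the field generated over $k$ by all these ratios.

\begin{lem}\label{minors}
The field $K_1$ is algebraic over $Q$.
\end{lem}

\begin{proof}[Proof of the lemma]
Let $\overline Q$ be the algebraic closure of $Q$ in $K_2$. In this proof, we
extend scalars from $K_1$ to $K_2$ without changing the notation. We show that
$(F_1,x_1,\cF)$ is then defined over $\overline Q$.

Trivialize the lines $M|_{x^{(i)}}$. The non-zero minors become the coordinates
of a point of a split torus. Rescaling the trivializations and the two bases
gives an action of $\mathbb G_m^{\nu+3}$ on this torus. The characters of the
quotient torus are the Laurent monomials of multidegree zero. Their values at
our point lie in $Q$. So, after rescaling, all minors lie in $\overline Q$.
This means that the subspaces $W_0\subset W\subset K_2^{\nu+1}$ are defined
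over $\overline Q$. Put $W'=W\cap\overline Q^{\,\nu+1}$. With respect to $W'$,
every point $\phi(x^{(i)})$ is defined over $\overline Q$.

The points $x^{(1)},\dots,x^{(\nu)}$ are independent generic points over $K_1$.
By the choice of $\nu$, a form of degree $d_0$ which vanishes at their images
vanishes on $F'$. Hence $F'$ is defined over $\overline Q$. So is its function
field, in such a way that ratios of elements of $W'$ are defined over
$\overline Q$. By \ref{model} and \ref{sheaf}, the variety $F_1$ and the sheaf
$\cF_0$ are defined over $\overline Q$. The point $x_1$ is an isolated point of
the fiber of $\phi$ over $\phi(x_1)$, so it is defined over $\overline Q$. The
same then holds for $A_1$ and $b$.

The bundle $\Theta$ is also defined over $\overline Q$. Indeed, the
N\'eron--Severi group does not change under extensions of algebraically closed
fields, and each class contains only finitely many symmetric line bundles. We
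thus obtain a $\overline Q$-structure on the rational sections of $M$. The
space $W_0=H^0(\cF_0\otimes L^j)$ is defined over $\overline Q$ for this
structure.

Choose $0\ne s\in W_0$ defined over $\overline Q$ for this structure, and
choose $0\neq s'\in W_0\cap W'$. The spaces of functions $W_0/s$ and $W_0/s'$
are both defined over $\overline Q$. Hence so is the space
$$
\{g \mid g\cdot(W_0/s)\subset W_0/s'\}.
$$
A function which preserves a non-zero finite-dimensional space of functions is
constant. So this space is the line spanned by $s/s'$. After rescaling, $s'$ is
therefore defined over $\overline Q$ as a section of $M$. Then so is
$W=s'\cdot(W/s')$. Since $W$ generates $\cF\otimes L^j$, the sheaf $\cF$ is
defined over $\overline Q$, as claimed.

Lemma \ref{descent} and the minimality of $K_1$ now give
$$
\trdeg K_1\leq\trdeg Q-\trdeg_{K_1}(K_1Q).
$$
In other words, $\trdeg(K_1Q)\leq\trdeg Q$.
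\end{proof}

Fix a height $H$ as in Proposition \ref{small}, and put $m=2\nu+1$.

\begin{lem}\label{extract}
For each $z\in K_1$, there is a constant $c>0$ with the following property. For
every $\varepsilon>0$, there is $0\neq\tau\in\ell^{\otimes m}$ such that
$$
w(\tau)\geq c\,z^-(w)-m\bigl(\varepsilon H(w)+nP(w)\bigr)
\quad\text{for all places }w .
$$
\end{lem}

\begin{proof}[Proof of the lemma]
\emph{Step 1: an equation for $z$.} By Lemma \ref{minors}, there is a relation
\begin{equation}\label{eqz}
\Gamma z^d+\Gamma_{d-1}z^{d-1}+\dots+\Gamma_0=0,\qquad
\Gamma\neq0,\quad d\geq1 .
\end{equation}
Here $\Gamma$ and the $\Gamma_i$ are multihomogeneous polynomials in the
minors, with coefficients in $k$, all of one multidegree. Let
$(\mu_0,\dots,\mu_\nu)$ be the first part of this multidegree. Let
$\ell_1\subset\ell$ be the $K_1$-line $\omega_{F_1}|_{x_1}=M|_{x_1}$. Let $W^a$
be the span of the products of $a$ elements of $W$. For $t\geq1$, put
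$$
\mathcal V_t=\ell_1^{\otimes t\mu_0}\otimes W^{t\mu_1}\otimes\dots\otimes
W^{t\mu_\nu},
$$
with tensor products over $K_1$. Then $\Gamma,\Gamma_i\in\mathcal V_1$.

We view $\Gamma$ as a section of a line bundle on $F_1^\nu$ near
$(x_1,\dots,x_1)$. Let $\mu$ be its order of vanishing at this point. A change
of the bases of $W$ and $W_0$ multiplies \eqref{eqz} by a non-zero constant. So
$d$, $\mu$ and the $\mu_i$ do not depend on the bases. Choose $c>0$ with
$2c\mu<1$ and $2c\mu_i\leq1$ for all $i$.

Now fix $\varepsilon>0$, and take the bases from Proposition \ref{small}(2).
Let $\mathcal M_t\subset\mathcal V_t$ be the $k$-span of the tensors
$$
u_0(x_1)\otimes u_1\otimes\dots\otimes u_\nu,
$$
where each $u_i$ is a product of $t\mu_i$ elements of these two bases. We have
$\Gamma,\Gamma_i\in\mathcal M_1$. Hence $\Gamma^t\in\mathcal M_t$. By
\eqref{eqz} and induction on $t$, we also have
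\begin{equation}\label{power}
z^t\,\Gamma^t\in\mathcal M_t+z\mathcal M_t+\dots+z^{d-1}\mathcal M_t .
\end{equation}

\emph{Step 2: the definition of $\tau$.} Let $q=p^e$ be large, and put
$t=\lfloor2cq\rfloor$. Then
$$
t\mu<q,\qquad t\mu_i\leq q,\qquad (t-d)/q\geq c .
$$
Choose an element $s$ of the basis of $W$ with $s(x_1)\neq0$. Let
$v_1,\dots,v_\nu$ belong to the spanning set in Proposition \ref{small}(1).
Define $\Phi:\mathcal V_t\to\ell_1^{\otimes m}$ by
\begin{multline*}
\Phi(\lambda\otimes u_1\otimes\dots\otimes u_\nu)\\
=\bigl(\lambda\, s(x_1)^{q-t\mu_0}\bigr)^{1/q}\cdot
\prod_{i=1}^{\nu}\Tr^e\bigl(u_i\,s^{q-t\mu_i}\,v_i\bigr)(x_1).
\end{multline*}
The first factor lies in $\ell_1$. In the other factors, $\Tr^e$ is applied to
a section of $\omega\otimes(M\otimes L^j)^q$, so each of them lies in
$\ell_1^{\otimes2}$. Every factor is additive and $q^{-1}$-linear over $K_1$.
Hence $\Phi$ is well defined and additive, and
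$\Phi(\alpha\gamma)=\alpha^{1/q}\Phi(\gamma)$ for $\alpha\in K_1$. We put
$\tau=\Phi(\Gamma^t)$.

\emph{Step 3: we can arrange that $\tau\ne0$.} Choose local coordinates
centered at $x_1$ of the form $y_a=\lambda_a/\theta_{0,1}^{j_1}$, with
$\lambda_a\in H^0(L^{j_1})$. Choose $\sigma_0\in H^0(\cF\otimes L^{j_0})$ with
$\sigma_0(x_1)\neq0$. Since $j\geq j_0+nj_1$, the sections
$\sigma_0\,y^\alpha\,\theta_{0,1}^{\,qj-j_0}$ with $0\leq\alpha_a<q$ belong to
$H^0(\cF\otimes L^{qj})$. So this space maps onto the stalk at $x_1$ modulo
$(y_1^q,\dots,y_n^q)$. Consequently, the products $v_1\otimes\dots\otimes v_\nu$
span the algebra
$$
B=K_1[y_{ia}]/(y_{ia}^q)\qquad(1\leq i\leq\nu,\ 1\leq a\leq n),
$$
where $y_{ia}$ is $y_a$ on the $i$-th factor of $F_1^\nu$.

By \ref{trace}(b), $\tau^q$ is the coefficient of $\prod y_{ia}^{q-1}$ in the
product of $\Gamma^t$, a fixed unit of $B$, and
$v_1\otimes\dots\otimes v_\nu$. This coefficient defines a perfect pairing on
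$B$. The image of $\Gamma^t$ in $B$ is not zero, because its order of vanishing
is $t\mu<q$. Hence $\tau\neq0$ for some choice of $v_1,\dots,v_\nu$.

\emph{Step 4: the estimate.} Let $w$ be a place. By (U2) and Proposition
\ref{forms}(4), all sections of $\cF\otimes L^j$ and $\cF\otimes L^{qj}$ are
regular on $U_\LL$. Consider a generator of $\mathcal M_t$. By Proposition
\ref{small},
$$
\tw(u_is^{q-t\mu_i}v_i)\geq-2\varepsilon qH(w)\qquad(1\leq i\leq\nu).
$$
The trace $\Tr^e$ of this section is regular on the smooth variety $U_\LL$. By
Lemma \ref{two}, its value at $x_1$ has valuation at least
$-2(\varepsilon H(w)+nP(w))$. By Lemma \ref{two}(2), the first factor in the
definition of $\Phi$ has valuation at least $-(\varepsilon H(w)+nP(w))$.
Therefore
$$
w(\Phi(\gamma))\geq-m\bigl(\varepsilon H(w)+nP(w)\bigr)
\qquad\text{for all }\gamma\in\mathcal M_t .
$$
If $w(z)\geq0$, we apply this to $\gamma=\Gamma^t$ and we are done. If
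$w(z)<0$, we apply $\Phi$ to \eqref{power}. We get
$$
z^{t/q}\,\tau=\sum_{i<d}z^{i/q}\,\Phi(\gamma_i),\qquad
\gamma_i\in\mathcal M_t .
$$
Hence
$w(\tau)\geq\frac{t-d}{q}\,z^-(w)-m(\varepsilon H(w)+nP(w))$. Since
$(t-d)/q\geq c$, the lemma is proved.
\end{proof}

We now finish the proof of the theorem. Write $H=z_1^-+\dots+z_s^-$. We may
enlarge $H$ from the start, so we assume that $s\geq1$ and that the $z_i$
include a transcendence basis of $K_1$ over $k$. Apply Lemma \ref{extract} to
each $z_i$, and let $c$ be the least of the constants. Take
$\varepsilon=c/(2sm)$, and let $\tau\in\ell^{\otimes sm}$ be the product of the
resulting elements. Then $\tau\neq0$, and
$$
w(\tau)+sm\cdot nP(w)\geq\tfrac c2\,H(w)\qquad\text{for all }w .
$$
Choose an integer $N\geq2/c$. Then $\tau^N$ and all the $z_i\tau^N$ satisfy the
inequalities of Lemma \ref{norm} with $D=nP$. So $\kappa(X,K_f+nP)\geq0$, and
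every $z_i$ is algebraic over $\cN(K_f+nP)$. This is \eqref{key}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{int1} and \ref{int2}]
Theorem \ref{int2} follows from Theorem \ref{main}, since $K_{X/Y}\geq K_f$.
The second inequality of Theorem \ref{int1} is part of Theorem \ref{main}.

For the first inequality, we may assume $\kappa(Y)\geq0$. Choose a normal
projective model $X'$ of $X$ with $\kappa(X',K_{X'})=\kappa(X)$. Passing to a
higher model does not increase the Iitaka dimension of the canonical divisor.
So we may assume that $X'$ maps to $Y$. Theorem \ref{main} for $X'\to Y$ gives
$$
\kappa(X)\geq\kappa(Y)+\kappa(X'_\eta,K_{X'_\eta})
\geq\kappa(Y)+\kappa(X_\eta).\qedhere
$$
\end{proof}

In relative dimension one, the hypothesis only excludes rational fibers. The
examples of \cite{CEKZ} show that it cannot be dropped.

\begin{cor}
Let $f:X\to Y$ be a separable fibration of relative dimension one. If
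$X_{\overline\eta}$ is not a rational curve, then
$\kappa(X)\geq\kappa(Y)+\kappa(X_\eta)$.
\end{cor}

For the fibers of Example \ref{example}, this exceeds the bound of \cite{CZ} by
one.

\section{An estimate on abelian varieties}\label{s5}

It remains to prove the estimate used in Lemma \ref{bound}. It follows from the
theorem of the cube and the N\'eron mapping property, and it does not use the
previous sections.

\begin{say}\label{ext}
Let $O$ be a discrete valuation ring with valuation $w$ and fraction field $k'$.
Let $U$ be a smooth integral $O$-scheme with integral special fiber and with a
section $u$. Consider a line bundle on the generic fiber which is trivialized
along $u$. It extends to $U$, because $U$ is regular. Two extensions differ by
a multiple of the special fiber, which is the divisor of a uniformizer. Hence
there is exactly one extension for which the trivialization generates along
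$u$. We call it the \emph{normalized extension}. By uniqueness, isomorphisms
which respect the trivializations extend to the normalized extensions.
\end{say}

\begin{prop}\label{neron}
Let $A$ be an abelian variety over $k'$. Let $\Theta$ be a symmetric line
bundle on $A$, trivialized at $0$, and let $\theta\in H^0(A,\Theta)$. There is
a number $e\geq0$, depending only on these data and on $w$, with the following
property.

Let $(U,u)$ be as in \ref{ext}, and let $\beta:U_{k'}\to A$ be a morphism with
$\beta(u)=0$. Then for every $l\geq1$, the section $\beta^*[l]^*\theta$ of the
normalized extension of $\beta^*\Theta^{l^2}$ has order at least $-e$ along the
special fiber. Orders are normalized so as to extend $w$.

If $A$ extends to an abelian scheme over $O$, together with $\Theta$, its
trivialization and $\theta$, then we can take $e=0$.
\end{prop}

\begin{proof}
Let $\mathcal A$ be the identity component of the N\'eron model of $A$ over $O$
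(see \cite[1.3, Corollary 2]{BLR1}). Let $\Theta_{\mathcal A}$ be the
normalized extension of $\Theta$ with respect to the zero section. Choose
$0\neq c\in O$ such that $c\theta$ extends to a section of
$\Theta_{\mathcal A}$, and put $e=w(c)$. An abelian scheme is the N\'eron model
of its generic fiber. So in the last case of the statement we can take $c=1$.

The theorem of the cube gives $[l]^*\Theta\simeq\Theta^{l^2}$, compatibly with
the trivializations \cite[Section 6]{Mu}. By \ref{ext}, this extends to
$[l]^*\Theta_{\mathcal A}\simeq\Theta_{\mathcal A}^{l^2}$.

The N\'eron mapping property extends $\beta$ to a morphism from $U$ to the
N\'eron model. It sends $u$ to the zero section. Since the special fiber of $U$
is connected, the image lies in $\mathcal A$. The bundle
$\beta^*\Theta_{\mathcal A}$ is the normalized extension of $\beta^*\Theta$.
Thus $\beta^*[l]^*(c\theta)$ is a regular section of its $l^2$-th power on $U$,
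which proves the proposition.
\end{proof}

\end{document}
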